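\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\OO}{\mathcal O}
\newcommand{\negl}{\mathcal O(d^{-\infty})}
\newcommand{\E}{\mathbf E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Severi degrees with a positive density of nodes]
{Asymptotics of Severi degrees with a positive density of nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the asymptotic number of plane curves of degree $d$ with $\de$ nodes, including the constant factor, when $\de$ and the genus are both of order $d^2$. The answer is governed by G\"ottsche's generating function, which is known to give the exact number for $\de\le 2d-2$. We continue this function analytically to the whole positive axis, and we show that it approximates the generating polynomial of the Severi degrees there, up to a relative error smaller than any power of $1/d$. The proof uses floor diagrams, string equations, and a deformation equation for the free energy.
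\end{abstract}

\keywords{Severi degrees, Gromov--Witten invariants, G\"ottsche's formula, floor diagrams, string equations. 2020 MSC: 14N10, 14N35, 05A16.}

\maketitle

\section{Introduction and statement of the main results}

The asymptotic enumeration of plane curves goes back to the work \cite{DFI} of Di Francesco and Itzykson, who considered curves of large degree with either a fixed genus or a fixed number of nodes. These are the two ends of a range of about $d^2/2$ possible genera. Our purpose is to solve the problem in the bulk of this range.

The Severi degree $N^{d,\de}$ is the number of reduced, possibly reducible, plane curves of degree $d$ with $\de$ nodes which pass through $\frac{d(d+3)}2-\de$ general points. The irreducible ones are counted by the Gromov--Witten invariant $N_{g,d}$ of $\mathbb P^2$, where $g=\frac{(d-1)(d-2)}2-\de$. We introduce the polynomial
\begin{equation}
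Z_d(x)=\sum_{\de\ge0}N^{d,\de}x^\de ,
\end{equation}
and throughout the paper we relate $x$ to a second variable $q$ by
\begin{equation}\label{xq}
x=x(q)=\sum_{l,w\ge1}l\,w^2q^{lw}=q+6q^2+12q^3+\ldots
\end{equation}
This quasimodular form maps $[0,1)$ increasingly onto $[0,\infty)$.

G\"ottsche \cite{Got} conjectured, and Tzeng \cite{Tz} proved (see also \cite{KST}), that there are two universal power series,
\[
B_1(q)=1-q-5q^2+\ldots,\qquad B_2(q)=1+5q+2q^2+\ldots,
\]
with the following property. Let $L$ be a line bundle on a smooth rational surface $S$ with canonical class $K$, and put
\begin{equation}\label{Got}
G_{S,L}=\Big(\frac xq\Big)^{\chi(L)}B_1^{K^2}B_2^{L\cdot K}\,\Theta,\qquad
\Theta=\frac1{\sqrt{x'(q)}}\prod_{k\ge1}(1-q^k)^{-12}.
\end{equation}
If $L$ is $\de$-very ample, then the coefficient of $x^\de$ in $G_{S,L}$ is the number of $\de$-nodal curves in $|L|$ through $\dim|L|-\de$ general points. For plane curves \eqref{Got} becomes
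\begin{equation}
G_d=\Big(\frac xq\Big)^{\frac{(d+1)(d+2)}2}B_1^{9}\,B_2^{-3d}\,\Theta .
\end{equation}

Our first result makes sense of $G_{S,L}$ for all $x>0$.

\begin{theorem}\label{Th1}
The series $B_1$ and $B_2$ converge near $q=0$, and they continue to positive real analytic functions on $[0,1)$. On this interval
\begin{align}
\ln B_2(q)&=\frac1{4\pi}\int_0^{2\pi}\ln\bigg(\sum_{l,w\ge1}w^3q^{lw-1}\,
\frac{\sin^2(l\theta/2)}{\sin^2(\theta/2)}\bigg)d\theta=\sum_{j\ge1}y_j,\label{B2}\\
\ln B_1(q)&=\sum_{j\ge1}\big[(j-1)y_j+\ln(1-q^j)\big],\label{B1}
\end{align}
where $y_j=y_j(q)$ is the exponentially decreasing sequence of Proposition \ref{layer}.
\end{theorem}

We write $\negl$ for a quantity which is $\OO(d^{-k})$ for every $k$.

\begin{theorem}\label{Th2}
As $d\to\infty$,
\begin{equation}\label{main}
Z_d(x)=G_d\,\big(1+\negl\big),
\end{equation}
uniformly for $x$ in compact subsets of $(0,\infty)$.
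\end{theorem}

The proof gives the same statement for Hirzebruch surfaces, see \eqref{Hirz}. To describe the individual Severi degrees, put
\[
f=\ln\frac xq,\qquad f_1=\frac32\,f-3\ln B_2,
\]
and let a dot denote $x\,d/dx$. If $\mu$ and $V$ are the mean and the variance of the exponent of $q$ in \eqref{xq}, the terms being used as weights, then $\dot f=1-1/\mu$ and $\ddot f=V/\mu^3>0$. Hence $\dot f$ increases from $0$ to $1$.

\begin{theorem}\label{Th3}
Fix $\ep>0$. Suppose that $\rho=2\de/d^2$ lies in $[\ep,1-\ep]$, and define $q\in(0,1)$ by $\dot f=\rho$. Then as $d\to\infty$, uniformly in $\de$,
\begin{equation}\label{LLT}
N^{d,\de}=\frac{e^{-\dot f_1^2/\ddot f}}{d\,\sqrt{\pi\ddot f}}\;
\frac{G_d}{x^{\de}}\;\big(1+o(1)\big).
\end{equation}
Moreover, $N_{g,d}=N^{d,\de}\big(1+\negl\big)$ for $g=\frac{(d-1)(d-2)}2-\de$, so that \eqref{LLT} holds for the Gromov--Witten invariants as well.
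\end{theorem}

In particular,
\begin{equation}\label{entropy}
\frac2{d^2}\ln N_{g,d}=\min_{0<q<1}\big[(1-\rho)\ln x(q)-\ln q\big]+\OO(d^{-1}).
\end{equation}
Thus the growth rate is determined by the quasimodular form which counts curves on K3 surfaces \cite{BL}. The transitional ranges $1\ll g\ll d^2$ and $d\ll\de\ll d^2$ are not treated here.

Let us compare these results with what is known. Every $N^{d,\de}$ can be computed from the recursion of Caporaso and Harris \cite{CH}. For fixed genus, the asymptotics predicted in \cite{DFI} was proved by Tian and Wei \cite{TW} for $g=0,1$ (see also Zinger \cite{Zin}), and recently by Guo, Tian and Xu \cite{GTX} for every $g$. For fixed $\de$, Fomin and Mikhalkin \cite{FM} proved that $N^{d,\de}$ is eventually a polynomial in $d$. Kleiman and Shende \cite{KS} proved that $Z_d$ and $G_d$ have the same coefficients for $\de\le 2d-2$. The coefficients which determine $Z_d(x)$ at a fixed $x>0$ have $\de$ of order $d^2$, far beyond this threshold. We know of no earlier asymptotic formula in that range, even with the precision of \eqref{entropy}.

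Our method has some resemblance to the analysis of the cubic random matrix model by Bleher and Dea\~no \cite{BD}. They expand the string equations around their leading solution, check that the resulting linear system does not degenerate, and recover the free energy by integrating a deformation equation from a point where it is known. Our proof takes the following form:
\begin{itemize}
\item We write $Z_d$ as a Taylor coefficient of a function of $d+1$ variables. The leading order string equations have a positive solution, which away from the boundary is the constant $q$ of \eqref{xq}. Their linearization is invertible for every $x>0$, so there is no critical point.
\item We prove a rough concentration estimate near the boundary. Its role is similar to that of the Riemann--Hilbert analysis of \cite{BD}. The string equations then show that all corrections in powers of $1/d$ vanish.
\item We integrate a deformation equation which detaches one variable from the others. This determines the free energy up to a constant, and the constant is found by counting curves on the surface $\mathbb F_1$ in two ways.
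\end{itemize}

Several ingredients come from elsewhere. Proposition \ref{floor} restates the floor diagram formula of Brugall\'e and Mikhalkin \cite{BM}, in a form close to the long-edge graphs of \cite{BCK,Liu}. Liu and Osserman \cite{LO} used such graphs to study \eqref{Got}, and the series $B_1$, $B_2$, for toric surfaces at the level of formal power series, and the sum over partitions in Section \ref{S6} has a counterpart in their work. For a fixed number of variables, the main term \eqref{WQ} is the contribution of a multiple point in the sense of Pemantle and Wilson \cite{PW}. The improvement of rough concentration by exact equations is familiar from random matrix theory, see \cite{BG}.

Section \ref{S2} introduces the partition function, and Section \ref{S3} its equilibrium. The concentration estimates are in Section \ref{S4}, and the string and deformation equations in Section \ref{S5}. Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{S6}, and Theorem \ref{Th3} in Section \ref{S7}. The Appendix contains the proof of Proposition \ref{layer}.

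\section{Floor diagrams and the partition function}\label{S2}

A \emph{profile} is a nonincreasing sequence $\be=(\be_1,\ldots,\be_h)$ of nonnegative integers. We write $|\be|=\sum\be_j$, and we call the indices $1,\ldots,h$ \emph{gaps}. If $\be$ is concave, let $\Delta(\be)$ be the convex hull of the points $(0,j)$ and $(\be_j,j)$. This polygon defines a toric surface with a line bundle $L$, and
\begin{equation}\label{toric}
\chi(L)=|\be|+h,\qquad -L\cdot K=\be_1+\be_h+2(h-1).
\end{equation}
All surfaces that we use are smooth, so that $K^2$ is $12$ minus the number of sides. The profile
\[
T_d=(d,d-1,\ldots,0)
\]
gives plane curves of degree $d$. A positive arithmetic progression with difference $-m$ gives the Hirzebruch surface $\mathbb F_m$. Let $Z_\be(x)$ be the generating polynomial of the numbers of $\de$-nodal curves in $|L|$ which contain no toric boundary divisor and pass through $|\be|+h-1-\de$ general points. It depends only on the unimodular equivalence class of $\Delta(\be)$. We write $G_\be$ for the function \eqref{Got}.

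A \emph{letter} is a pair $e=(I,w)$, where $I$ is a nonempty interval of gaps and $w\ge1$ is an integer, with $w=1$ if $I$ contains $1$ or $h$. We identify $e$ with the vector $w\mathbf 1_I$, and we call $|e|=w|I|$ its \emph{size}. We write $e\ni j$, and say that $e$ covers $j$, if $j\in I$. The letters $(\{j\},1)$ are called \emph{short}. A \emph{configuration} consists of $h$ finite words, where the $j$-th word is made of letters covering $j$. Its \emph{load} is the sum of all its letters. With $a_e=w^2$, put
\begin{equation}\label{P}
S_j(z)=\sum_{e\ni j}a_ez^e,\qquad
P(\be)=[z^\be]\prod_{j=1}^h\frac1{1-S_j(z)/x}\,.
\end{equation}
Thus $P(\be)$ is the sum of $\prod(a_e/x)$ over the configurations of load $\be$.

\begin{proposition}\label{floor}
For a concave profile $\be$,
\begin{equation}\label{ZP}
Z_\be(x)=x^{|\be|}\sum_{\be'}P(\be'),
\end{equation}
where $\be'$ runs over the profiles with $\be'_1=\be_1$ whose consecutive differences are a permutation of those of $\be$.
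\end{proposition}

\begin{proof}
By \cite{BM} (see \cite{FM,AB,LO} for reducible curves), the curves are counted by isomorphism classes of marked floor diagrams, each with multiplicity the product of the squares of its edge weights. Irreducible curves correspond to connected diagrams.

A marked floor diagram has $h-1$ ordered floors, among which the numbers $\be_j-\be_{j+1}$ are distributed in any order. It has weighted edges between floors, $\be_1$ edges unbounded to the left, and $\be_h$ edges unbounded to the right. Unbounded edges have weight $1$, and an edge unbounded on both sides represents a fiber through one of the points. At each floor the total weight of the edges drops by the number assigned to that floor. The marking is a linear order on floors and edges together, in which each edge lies between its ends. There are as many floors and edges as points.

The floors divide the marking into $h$ gaps. Record each edge by its weight and the interval of gaps that it spans, and read off the edges placed in each gap. This is a bijection onto the configurations whose load is one of the profiles $\be'$. A configuration with $n$ letters has $\de=|\be|-n$.
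\end{proof}

We will need a deformation of the weights. For $\sg=(\sg_1,\sg_2)\in[0,1]^2$, let
\begin{equation}\label{def}
a_e=w^2\prod_{i\in\{1,2\}:\ \{i,i+1\}\subset I}\sg_i^{\,w}.
\end{equation}
The original weights correspond to $\sg=(1,1)$. When $\sg_i=0$, the gaps $j\le i$ do not interact with the others.

\section{The equilibrium}\label{S3}

In this section $0<x\le X$. The positive constants $c$, $C$ may change from line to line. They depend on $X$, but not on $h$, $x$ or $\sg$.

\subsection{Construction}
The leading order string equations are
\begin{equation}\label{eq}
S_j(\xi)=x,\qquad j=1,\ldots,h.
\end{equation}

\begin{proposition}\label{exist}
System \eqref{eq} has a unique positive solution $\xi$, and it is smooth in $\sg$. Put
\begin{equation}
p_e=\frac{a_e\xi^e}x,\qquad p_j=\frac{\xi_j}x,\qquad M_{ij}=\sum_{e\ni i,j}w\,p_e .
\end{equation}
Then $c\le p_j\le1$ for all $j$, and $\xi_j\le1-c$ for $1<j<h$. The matrix $M$ is symmetric with spectrum in $[c,C]$, and
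\begin{equation}\label{decay}
p_e\le Ce^{-c|e|},\qquad |M_{ij}|+|(M^{-1})_{ij}|\le Ce^{-c|i-j|}.
\end{equation}
\end{proposition}

\begin{proof}
The function $x^{-1}\sum_e a_ez^e/w-\sum_j\ln z_j$ is strictly convex in the variables $\ln z_j$, on the domain where $z_j<1$ for $1<j<h$. It tends to $+\infty$ at the boundary and at infinity, because of the letters with $|I|=1$. Its unique critical point is $\xi$, and its Hessian there is $M$.

Keeping only the letters with $I=\{j\}$ in \eqref{eq}, we get $\xi_j\le x$, and $\sum_w w^2\xi_j^w\le x$ for $1<j<h$. This gives the upper bounds for $\xi_j$, $p_e$ and $M_{ij}$. Then $x=S_j(\xi)\le C\xi_j$, so $p_j\ge c$. Since $M=\sum_e wp_e\mathbf 1_I\mathbf 1_I^{T}$, the short letters give $M\ge c$.

For the inverse we use the argument of Combes and Thomas \cite{CT}. Conjugation by $\operatorname{diag}(e^{\pm\ep j})$ changes $M$ by $\OO(\ep)$ in norm. For small $\ep$ the conjugated matrices therefore have bounded inverses, which gives \eqref{decay}.
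\end{proof}

By \eqref{eq}, the numbers $p_e$ with $e\ni j$ form a probability distribution. Its mean is the $j$-th column of $M$, and $p_j$ is the probability of the short letter. From now on the \emph{weight} of a configuration is $\prod p_e$, and
\[
R(\be)=\xi^\be P(\be)
\]
is the total weight of the configurations of load $\be$. We factor the partition function as follows:
\begin{equation}\label{WQ}
x^{|\be|}P(\be)=W(\be)Q(\be),\qquad
W(\be)=\frac{\prod_jp_j^{-\be_j}}{\det M},\qquad Q(\be)=R(\be)\det M .
\end{equation}

\subsection{Positivity}
We expect the lengths of the words to be close to the vector $M^{-1}\be$. The next result will show that this vector is positive up to the boundary gap $j=1$, however large $x$ is.

\begin{proposition}\label{pos}
The vector $\nu=M^{-1}\mathbf 1$ satisfies $c\le\nu_j\le C$.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the graph Laplacian of the path $1,\ldots,h$, and let $H=\mathcal LM$. Then $H\nu=0$, and the columns of $H$ sum to zero. Put $t(I)=\sum_w wp_{(I,w)}$. For $k<j<h$ we have
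\[
H_{jk}=\sum_{i\le k}\big(t([i,j])-t([i,j-1])\big)\le-(1-\xi_j)\sum_{i\le k}t([i,j-1]),
\]
while $H_{hk}=-\sum_{i\le k}t([i,h-1])$ for $k<h$. The mirror formulae hold for $k>j$. Hence the off-diagonal entries of $H$ are nonpositive, and $H_{j,j\pm1}\le-c$.

It follows that $-H^T$ generates an irreducible Markov chain, and that $\nu$ is a multiple of its stationary distribution. The multiple is positive, since $M\nu=\mathbf 1$. The $j$-th equation in $H\nu=0$ now gives $\nu_{j\pm1}\le C\nu_j$. By \eqref{decay} we have $\nu_j\le C$, and so $\sum_{|k-j|\le A}M_{jk}\nu_k\ge\frac12$ for a constant $A$. Together these inequalities imply $\nu_j\ge c$.
\end{proof}

\subsection{The large $h$ behavior}
Without boundaries, the constant sequence $\xi_j=q$ would solve \eqref{eq}, and $M$ would be the Toeplitz matrix with symbol
\[
\hat M(\theta)=\frac1x\sum_{l,w\ge1}w^3q^{lw}\,\frac{\sin^2(l\theta/2)}{\sin^2(\theta/2)}\,.
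\]
We put $\kappa=\frac1{2\pi}\int_0^{2\pi}\ln\hat M(\theta)\,d\theta$.

\begin{proposition}\label{layer}
Let $\sg=(1,1)$. There are functions $y_j=\OO(e^{-cj})$ and $\kappa_0$ of $x$, independent of $h$, such that
\begin{equation}\label{lay}
\begin{aligned}
\ln(\xi_j/q)&=y_j+y_{h+1-j}+\OO(e^{-ch}),\\
\ln\det M&=\kappa(h-1)+\kappa_0+\OO(e^{-ch}).
\end{aligned}
\end{equation}
All these functions are analytic, and the estimates are uniform, in a complex neighborhood of $[0,X]$.
\end{proposition}

The proof is given in Appendix \ref{App}.

\section{Concentration estimates}\label{S4}

In this section and the next, $x$ lies in a compact subset of $(0,\infty)$, the parameter $\sg$ is arbitrary, and $\be$ is a profile with
\begin{equation}\label{hyp}
\be_1=d,\qquad \be_j-\be_{j+1}\le m,\qquad 1\le h\le 2d^{1.01}.
\end{equation}
Here $m$ is fixed and $d$ is large. All estimates are uniform under these conditions, and all indices of gaps are understood to be at most $h$. By \eqref{decay},
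\begin{equation}\label{nstar}
n^*:=M^{-1}\be\quad\text{satisfies}\quad n^*_j=\nu_j\be_j+\OO(1).
\end{equation}

We choose a configuration of load $\be$ at random, with probability proportional to its weight. Let $k_{j,e}$ be the number of copies of $e$ in the $j$-th word, let $n_j\le d$ be the length of this word, and let $s_j$ be its number of short letters. We call the array $(k_{j,e})$ the \emph{content}. The total weight of the configurations with a given content is
\[
\prod_j n_j!\prod_{e\ni j}\frac{p_e^{k_{j,e}}}{k_{j,e}!}\,.
\]
Adding a letter $e$ to the $j$-th word multiplies this weight by
\begin{equation}\label{add}
p_e\,\frac{n_j+1}{k_{j,e}+1}\ \ge\ p_e .
\end{equation}

Put $b=\lceil\ln^2d\,\rceil$. A letter is \emph{small} if $|e|\le b$, and \emph{big} otherwise. At most $b^2$ small letters cover a given gap. Let
\[
r_j=\sum_{e\ni j\ \mathrm{small}}|k_{j,e}-n_jp_e|,
\]
and let $\la_j$ be the part of the load $\be_j$ which comes from big letters. Since $\be-Mn=\sum_j\sum_{e\ni j}(k_{j,e}-n_jp_e)\,e$, we have
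\begin{equation}\label{det}
|(M(n-n^*))_i|\le b\sum_{|j-i|\le b}r_j+\la_i+1 .
\end{equation}

We use two facts about a single word. First, suppose that it consists of at most $d$ independent letters with distribution $(p_e)_{e\ni j}$, and let $t_j$ be the total size of its big letters. Hoeffding's inequality and \eqref{decay} give
\begin{equation}\label{free}
\mathbf P(r_j>u)\le2b^2e^{-2u^2/(b^4d)},\qquad
\E\, e^{r_j/(b^2\sqrt d)}\le C,\qquad \E\, e^{ct_j}\le2 .
\end{equation}
Second, let $1\le n\le Cd$ be real, and suppose that the word has $\lfloor np_e\rfloor$ copies of every letter $e\ni j$ which is not short, and $s\le d$ short letters. It then has no big letters, and the weight of its content is at least
\begin{equation}\label{std}
\exp\big(-b^3-C(s-np_j)^2/n\big).
\end{equation}
Indeed, this weight is at least $\prod_e e^{-np_e}(np_e)^{k_{j,e}}/k_{j,e}!$, and Stirling's formula applies to each small letter. We call such a word \emph{standard} if $n=n_j^*$.

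\begin{lemma}\label{global}
We have $e^{-hb^5}\le R(\be)\le(d+1)^h$. With probability at least $1-e^{-d}$,
\begin{equation}\label{glob}
\sum_j\big(r_j+|n_j-n^*_j|\big)\le d^{1.53},\qquad \sum_j\la_j\le d^{1.02}.
\end{equation}
\end{lemma}

\begin{proof}
The words of a given length have total weight $1$, which gives the upper bound.

For the lower bound, take standard words at the gaps with $\be_j\ge b^4$, and only short letters at the other gaps. Choose the numbers $s_i$ so that the load is $\be$. We compare them with the identity $\be=Mn^*$. Rounding down removes a load between $0$ and $b^3+1$ from each gap. The gaps $j$ without a standard word contribute between $-C$ and $Cb^4$ to $(Mn^*)_i$, by \eqref{nstar}. Hence $s_i\ge n_i^*p_i-C$ and $s_i=n^*_ip_i+\OO(b^4)$. This shows that $s_i\ge0$ if $\be_i\ge b^4/2$. The remaining gaps are not reached by standard words, and there $s_i=\be_i$. By \eqref{std} and $p_j\ge c$, every word contributes a factor at least $e^{-Cb^4}$.

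To bound the probability of an event, we drop the constraint on the load, sum over the lengths of the words, and divide by $R(\be)$. By \eqref{free}, the probability that $\sum r_j>d^{1.52}$ or $\sum\la_j>d^{1.02}$ is at most
\[
e^{hb^5}(Cd)^h\big(e^{-d^{1.02}/b^2}+e^{-cd^{1.02}}\big)\le e^{-d}.
\]
The bound for $n-n^*$ follows from \eqref{det} and \eqref{decay}.
\end{proof}

This lemma controls most gaps, but it says nothing about the first few. To reach them we cut the configuration at a place where it is regular.

\begin{proposition}\label{local}
With probability at least $1-e^{-d^{0.8}}$,
\begin{equation}\label{good}
r_j+|n_j-n^*_j|+\la_j\le d^{0.96}\qquad\text{for all } j\le d^{0.7}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $h>3d^{0.8}$. If \eqref{glob} holds, then by averaging there is an integer $J\in[d^{0.8},2d^{0.8}]$ such that
\begin{equation}\label{cut}
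\sum_{|j-J|\le2b}\big(r_j+|n_j-n^*_j|\big)\le d^{0.74},\qquad
\sum_{|j-J|\le2b}\la_j\le d^{0.23}.
\end{equation}
Fix $J$, and consider the contents of load $\be$ which satisfy \eqref{cut}. Call a letter \emph{frozen} if it is big, covers $J$, and belongs to one of the first $J$ words. The \emph{outer part} consists of the contents of the words $j>J$ and of the frozen letters, each with the index of its word. Its weight is the product of the weights of these contents and of the factors $p_e$ of the frozen letters. The \emph{inner part} is what remains of the first $J$ words. By \eqref{add}, the weight of the whole content is at most $e^{d^{0.24}}$ times the product of the weights of its two parts.

Call an inner part \emph{irregular} if one of its words has $r_j>d^{0.95}$, or if its big letters have total size greater than $d^{0.95}$. By \eqref{free}, the irregular inner parts have total weight at most
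\begin{equation}\label{irr}
(d+1)^J\big(2Jb^2e^{-2d^{0.9}/b^4}+2^Je^{-cd^{0.95}}\big)\le e^{-d^{0.89}}.
\end{equation}
Suppose that the inner part is regular. A big letter of the outer part which meets $[1,J]$ covers $J$, so \eqref{cut} gives $r_j+\la_j\le 3d^{0.95}$ for $j\le J$ in the whole content. The left side of \eqref{det} is then $\OO(b^2d^{0.95})$ for $i\le J-b$, and it is $\OO(d)$ for all $i$. Now \eqref{decay} implies \eqref{good}.

It is therefore enough to prove that
\begin{equation}\label{outer}
\text{the outer parts which occur have total weight at most } e^{d^{0.85}}R(\be).
\end{equation}
Indeed, we can then multiply by \eqref{irr}, sum over $J$, and use Lemma \ref{global}.

Given an outer part, we complete it in a new way. We place standard words at the gaps $j\le J$ and add the frozen letters to them. Then we choose the numbers $s_i'$ of short letters at the gaps $i\le J+b$ so that the load is $\be$. The gaps $i>J+b$ need no correction, because neither the old inner part nor the new one reaches them. From $\be=Mn^*$ and \eqref{cut} we get
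\[
s_i'-n_i^*p_i=\OO(d^{0.23})\quad(i\le J-b),\qquad
s_i'-n_i^*p_i=\OO(d^{0.75})\quad(|i-J|\le b).
\]
These numbers $s_i'$ are positive, since $n_i^*\ge cd$ by \eqref{nstar} and Proposition \ref{pos}. By \eqref{std}, the standard words together contribute a factor at least $e^{-d^{0.81}}$. In each of the words $J<j\le J+b$ we have added or removed $\OO(d^{0.75})$ short letters, and by \eqref{add} each such step multiplies the weight by at least $1/d$. So the new content has at least $e^{-d^{0.82}}$ times the weight of the outer part. It also determines the outer part, apart from $b$ numbers between $0$ and $d$. This proves \eqref{outer}.

If $h\le3d^{0.8}$, we take $J=h$ and regard the whole content as the inner part. Then \eqref{irr} and the lower bound for $R(\be)$ give the result directly.
\end{proof}

On the event \eqref{good} we have
\begin{equation}\label{ratio}
n_j\ge cd,\qquad \frac{s_j}{n_jp_j}=1+\OO(d^{-0.04}),\qquad j\le d^{0.7}.
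\end{equation}

\begin{corollary}\label{big}
Let $\ell=Ab$, where $A\ge1$ is a fixed integer. For large $d$, the probability that some letter of size greater than $3\ell$ covers a gap in $[1,\ell]$ is at most $e^{-c\ell}$, where $c$ does not depend on $A$.
\end{corollary}

\begin{proof}
Take a content which satisfies \eqref{good} and has such a letter $e=(I,w)$. Then $w\le d^{0.96}$. Let $I'=I\cap[1,2\ell]$ and $u=w|I'|$, so that $u\ge\ell$. Delete $e$, and add $w$ short letters to every word $i\in I'$. If $I\ne I'$, add also the letter $e'=(I\setminus I',w)$ to the word $2\ell+1$. The load is unchanged.

We have $p_e\le Cw^2e^{-cu}p_{e'}$, where $p_{e'}=1$ if $I=I'$. By \eqref{add} and \eqref{ratio}, each new short letter multiplies the weight by $1+\OO(d^{-0.04})$. Hence the old weight is at most $Cd^3e^{-c\ell/2}$ times the new one. The old content is determined by the new one, the letter $e$, and the index of its word, and there are at most $d^C$ choices for the last two. Since $\ell\ge\ln^2d$, the result follows from Proposition \ref{local}.
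\end{proof}

\section{String equations and the free energy}\label{S5}

\subsection{The string equations}
Let $R_j(\be)$ be the total weight of the configurations of load $\be$, counted with the extra factor $n_j+1$. For a vector $\ga$ of nonnegative integers, put
\[
u(\ga)=\frac{R(\be-\ga)}{R(\be)},\qquad u_j(\ga)=\frac{R_j(\be-\ga)}{R(\be)}\,.
\]
Like recurrence coefficients of orthogonal polynomials, these are ratios of neighboring partition functions. A letter can be inserted into a word of length $n$ in $n+1$ places, so
\begin{equation}\label{mean}
\E\,k_{j,e}=p_e\,u_j(e).
\end{equation}
Let $\Gamma(A)$ be the set of $\ga$ with $|\ga|\le Ab$ and with support in $[1,Ab]$. Let $\nabla_i$ be the forward difference in $\ga_i$. For a function $v$, we denote by $\|v\|_{k,A}$ the maximum of $|\nabla_{i_1}\cdots\nabla_{i_k}v(\ga)|$ over $\ga\in\Gamma(A)$ and $i_1,\ldots,i_k\le Ab$.

\begin{lemma}\label{string}
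Fix $A$, and let $j\le Ab$. For every $k\ge0$,
\begin{equation}\label{apriori}
\|u\|_{k,A}=\OO(d^{-k/50}),\qquad \|u_j\|_{k,A}=\OO(d^{1-k/50}).
\end{equation}
If $A'$ is a sufficiently large constant, then for $\ga\in\Gamma(A)$ and $i\le Ab$,
\begin{equation}\label{str}
\begin{aligned}
u(\ga)&=\sum_{e\ni i,\ |e|\le A'b}p_e\,u(\ga+e)+\negl,\\
u_j(\ga)&=\sum_{e\ni i,\ |e|\le A'b}p_e\,u_j(\ga+e)+\de_{ij}\,u(\ga)+\negl .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Remove $\ga_i$ short letters from the $i$-th word, for every $i$. By \eqref{add},
\[
u(\ga)=\E\prod_ig_i(\ga_i),\qquad u_j(\ga)=\E\,(n_j+1-\ga_j)\prod_ig_i(\ga_i),
\]
where
\[
g_i(t)=p_i^{-t}\,\frac{\Gamma(s_i+1)\,\Gamma(n_i+1-t)}{\Gamma(s_i+1-t)\,\Gamma(n_i+1)}
\]
for integers $t\le s_i$, and $g_i(t)=0$ for larger integers. We always have $0\le g_i(t)\le C^t$, so the complement of the event \eqref{good} contributes $\negl$. On that event, \eqref{ratio} shows that $g_i$ is analytic for $|t|\le d^{0.03}$, with $\ln g_i(t)=\OO(|t|d^{-0.04})$. Cauchy's estimate on discs of radius $d^{0.02}$ gives \eqref{apriori}.

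To get \eqref{str}, classify the configurations of load $\be-\ga$ by the first letter of the $i$-th word. This gives \eqref{str} exactly, except for the configurations in which that word is empty or begins with a letter of size greater than $A'b$. Appending $\ga_l$ short letters to the $l$-th word, for every $l$, maps these injectively to configurations of load $\be$, and it multiplies the weight by at least $c^{|\ga|}$. By Proposition \ref{local} and Corollary \ref{big}, their contribution is at most $(d+1)C^{Ab}(e^{-d^{0.8}}+e^{-cA'b})$. This is $\negl$ for large $A'$.
\end{proof}

\subsection{Vanishing of the higher order terms}

\begin{proposition}\label{flat}
For fixed $A$, for $\ga\in\Gamma(A)$ and for $j\le Ab$,
\begin{equation}\label{uj}
u(\ga)=1+\negl,\qquad u_j(\ga)=\big(M^{-1}(\be+\omega-\ga)\big)_j+\negl,
\end{equation}
where
\[
\omega_i=\sum_{e\ni i}w\,p_e\,\tau_e,\qquad \tau_e=\sum_{j\in I}(M^{-1}e)_j .
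\]
\end{proposition}

\begin{proof}
We claim that for every $k\ge1$ and $A$ there is $A''$ such that
\begin{equation}\label{boot}
\|u\|_{k,A}\le C\|u\|_{k+1,A''}+\negl .
\end{equation}
Let $v$ be a difference of $u$ of order $k-1$ with indices at most $Ab$, and let $\ga\in\Gamma(A)$. By Lemma \ref{string}, applied with $A+1$,
\[
\sum_{e\ni i,\ |e|\le A'b}p_e\big(v(\ga+e)-v(\ga)\big)=\negl,\qquad i\le(A+1)b .
\]
Put $A''=A+A'+1$. Let $X_l=\nabla_lv(\ga)$ for $l\le A''b$, and $X_l=0$ for other $l$. For the letters in the sum,
\[
v(\ga+e)-v(\ga)=e\cdot X+\OO\big(|e|^2\|u\|_{k+1,A''}\big).
\]
Hence $(MX)_i=\OO(\|u\|_{k+1,A''})+\negl$ for $i\le(A+1)b$, and $(MX)_i=\OO(d)$ for all $i$. Applying $M^{-1}$ and using \eqref{decay}, we obtain \eqref{boot}.

Iterating \eqref{boot} and using \eqref{apriori}, we see that $\|u\|_{1,A}=\negl$. Since $u(0)=1$, this is the first formula in \eqref{uj}.

It follows that $u_j(\ga)+(M^{-1}\ga)_j$ satisfies the first equation in \eqref{str}. This function is $\OO(d)$, and its differences of order $k\ge2$ obey the second bound in \eqref{apriori}. The same argument gives
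\[
u_j(\ga)=u_j(0)-(M^{-1}\ga)_j+\negl .
\]
It remains to find $u_j(0)$. By \eqref{mean}, $\be_i=\sum_j\sum_{e\ni i,j}wp_eu_j(e)$. For $i\le Ab$, Corollary \ref{big} allows us to discard the letters of size greater than $3Ab$, and we get
\[
\be_i=\sum_jM_{ij}u_j(0)-\omega_i+\negl .
\]
For the other $i$, each term of this equation is $\OO(d)$. As $A$ is arbitrary, one more application of $M^{-1}$ finishes the proof.
\end{proof}

\subsection{The deformation equation}

\begin{proposition}\label{deform}
Under conditions \eqref{hyp}, the function $\ln Q(\be)$ varies by $\negl$ as $\sg$ ranges over $[0,1]^2$.
\end{proposition}

\begin{proof}
Let $\partial=\partial/\partial\sg_i$, and put $p_e'=(\partial a_e)\xi^e/x$ and $\eta_j=\partial\ln\xi_j$. We have $p'_e=\OO(e^{-c|e|})$, and $p_e'=0$ unless $e$ covers $i$ and $i+1$. Differentiation of \eqref{P}, of \eqref{eq} and of $\det M$ gives
\begin{align}
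\partial\ln P(\be)&=\sum_ep'_e\sum_{j\in I}u_j(e),\label{dP}\\
(M\eta)_j&=-\sum_{e\ni j}p_e',\notag\\
\partial\ln\det M&=\sum_e(p'_e+p_e\,e\cdot\eta)\,\tau_e=\sum_ep_e'\tau_e+\eta\cdot\omega .\notag
\end{align}

Fix $k$, and suppose that $\sg_i\ge d^{-k}$. Then $p'_e\le d^kwp_e$. By \eqref{mean} and Corollary \ref{big}, the letters of size greater than $3b$ contribute $\negl$ to \eqref{dP}. For the others we use \eqref{uj}, and we find
\[
\partial\ln P(\be)=-\eta\cdot(\be+\omega)-\sum_ep_e'\tau_e+\negl .
\]
Since $\partial\ln Q=\partial\ln P+\eta\cdot\be+\partial\ln\det M$, this says that $\partial\ln Q=\negl$.

For $\sg_i<d^{-k}$ a crude bound is enough. Split $e$ between the gaps $i$ and $i+1$ into two letters $e'$, $e''$. By \eqref{def}, $p_e'\le xp_{e'}p_{e''}$. Appending these letters to the words $i$ and $i+1$ shows that $p_{e'}p_{e''}R(\be-e)\le R(\be)$. So each term $p_e'u_j(e)$ is at most $x(d+1)$, and $\partial\ln Q=\OO(d^C)$, with $C$ independent of $k$. Integration over $\sg_i$ gives a variation $\OO(d^{C-k})$, and $k$ is arbitrary.
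\end{proof}

\begin{corollary}\label{peel}
Let $\sg=(1,1)$, let \eqref{hyp} hold, and let $2\le h\le d^{1.01}$. Then
\[
Q(\be_1,\be_2,\ldots,\be_h)=Q(\be_2,\ldots,\be_h)\big(1+\negl\big).
\]
\end{corollary}

\begin{proof}
Deform the left side to $\sg=(0,0)$ and the right side to $\sg=(0,1)$. Then $Q$ is a product over the groups of gaps which do not interact. On both sides the first gap carries only its short letter, and it contributes the factor $1$. This settles the case $h=2$. For $h\ge3$, the loads $\be_3,\ldots,\be_h$ contribute the same factor to both sides. The remaining factor on the left is
\[
M_{22}\,[z^{\be_2}]\Big(1-\sum_{w\ge1}p_{(\{2\},w)}z^w\Big)^{-1}.
\]
In a disc of radius $1+c$, the only pole of this function is a simple one at $z=1$, with residue $-1/M_{22}$. Hence the factor is $1+\OO(e^{-cd})$.
\end{proof}

\section{Proof of Theorem \ref{Th1} and Theorem \ref{Th2}}\label{S6}

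From now on $\sg=(1,1)$. Put $Y=\sum y_j$ and $Y'=\sum(j-1)y_j$. Suppose that the differences $\be_j-\be_{j+1}$ equal $m_1$ on the first third of a profile and $m_2$ on the last third, and that $\be_1=\OO(h)$. By Proposition \ref{layer},
\begin{equation}\label{lnW}
\ln W(\be)=|\be|f-(\be_1+\be_h)Y-(m_2-m_1)Y'-\kappa(h-1)-\kappa_0+\OO(e^{-ch}).
\end{equation}

We will apply this to rectangles, to trapezoids, and to the profiles
\[
U_{a,n}=(\underbrace{a+n,\ldots,a+n}_{n+1},\,a+n-1,\ldots,a).
\]
For $\be=U_{a,n}$, the profiles in \eqref{ZP} are $\be'=\be-\ga$, where $\ga$ lists the lengths of the diagonals of a partition contained in an $n\times n$ square. Hence
\begin{equation}\label{ZU}
Z_\be=W(\be)\sum_\ga\xi^\ga\,Q(\be-\ga).
\end{equation}
The vector $\ga$ vanishes at the gaps $1$ and $h$, so $\xi^\ga\le e^{-c|\ga|}$. If $|\ga|\le n/2$, it is supported at distance at least $n/2$ from them. Since $k$ has $e^{\OO(\sqrt k)}$ partitions, \eqref{lay} gives
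\begin{equation}\label{part}
\sum_\ga\xi^\ga=\prod_{k\ge1}(1-q^k)^{-1}+\OO(e^{-cn}).
\end{equation}
Formulae \eqref{lnW} and \eqref{part} hold for complex $x$ near $0$ as well, and therefore they hold for each Taylor coefficient.

\subsection*{Proof of Theorem \ref{Th1}}
We first show that
\begin{equation}\label{formal}
Q(\be)\equiv1\pmod{x^k}\qquad\text{if all }\be_j\ge2k .
\end{equation}
Write $S_j(xz)/x=z_j+F_j(z)$. Then
\[
x^{|\be|}P(\be)=\sum_{n_1,\ldots,n_h\ge0}[z^\be]\prod_j\frac{F_j(z)^{n_j}}{(1-z_j)^{n_j+1}}\,.
\]
A letter enters $F_j$ with the factor $x^{|e|-1}$, where $|e|\ge2$. So modulo $x^k$ the numerators have total degree less than $2k$. In Cauchy's formula there is then no residue at infinity, and we may take the residues at $z_j=1$ instead of those at $0$. We get
\[
x^{|\be|}P(\be)\equiv\sum_n\frac{(-1)^{|n|}}{n!}\,\partial_z^n\big(z^{-\be-\mathbf 1}F^n\big)\Big|_{z=\mathbf 1}.
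\]
By the Lagrange--Good formula \cite{Good}, the right side is the value of $z^{-\be-\mathbf 1}/\det(\de_{ij}+\partial_iF_j)$ at the solution of $z=\mathbf 1-F(z)$. This solution is $z_j=p_j$, and the value is $W(\be)$. This proves \eqref{formal}.

Take the constant profile $\be=(a,\ldots,a)$, with $a$ and $h$ large and comparable. The surface is $\mathbb P^1\times\mathbb P^1$. By \eqref{formal} and G\"ottsche's formula, $W(\be)\equiv G_\be$ modulo any fixed power of $x$. We compare \eqref{lnW} with \eqref{Got} and \eqref{toric}. The coefficients of $a$ and of $h-1$, and the remaining constant, give the identities of power series
\begin{equation}\label{ident}
Y=\ln B_2,\qquad \kappa=2\ln B_2-f,\qquad -\kappa_0=f+8\ln B_1+\ln\Theta .
\end{equation}
Thus \eqref{lnW} can be written as
\begin{equation}\label{WG}
W(\be)=\Big(\frac xq\Big)^{\chi(L)}B_1^8\,B_2^{L\cdot K}\,\Theta\;e^{-(m_2-m_1)Y'}\big(1+\OO(e^{-ch})\big).
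\end{equation}
Next take the pentagon $\be=U_{n,n}$, for which $K^2=7$ and $m_2-m_1=1$. From \eqref{ZU}--\eqref{formal}, \eqref{WG} and G\"ottsche's formula we obtain
\begin{equation}\label{identB1}
B_1=e^{Y'}\prod_{k\ge1}(1-q^k).
\end{equation}
The functions $Y$, $Y'$, $\kappa$, $\kappa_0$ are real analytic for $x\ge0$. So \eqref{ident} and \eqref{identB1} continue $B_1$ and $B_2$ to $0\le q<1$, and these identities remain valid there. They contain \eqref{B2} and \eqref{B1}. It also follows that \eqref{WG} holds for all $x>0$. \qed

\subsection*{Proof of Theorem \ref{Th2}}
We begin with the Hirzebruch surface $\mathbb F_m$. Let $\be$ be an arithmetic progression with difference $-m$, such that $\be_h$ and $h$ both lie between $cd$ and $Cd$. Corollary \ref{peel} removes the gaps one at a time, and $Q=1$ for a single gap. Hence $Q(\be)=1+\negl$. Since $K^2=8$, formula \eqref{WG} gives
\begin{equation}\label{Hirz}
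Z_\be(x)=G_\be\big(1+\negl\big).
\end{equation}

For the plane $K^2=9$, and \eqref{WG} gives
\[
Z_d=G_d\,\frac{Q(T_d)}{B_1}\big(1+\OO(e^{-cd})\big).
\]
We must therefore show that
\begin{equation}\label{QB}
Q(T_d)=B_1\big(1+\negl\big).
\end{equation}
Let $\be=U_{0,d}$. The polygon $\Delta(\be)$ is a trapezoid with vertical parallel sides, and it is equivalent to the polygon of the profile $(2d,2d-1,\ldots,d)$. Hence $Z_\be=G_\be(1+\negl)$ by \eqref{Hirz}. We now compute $Z_\be$ a second time, from \eqref{ZU}.

Let $D=\lceil d^{0.995}\rceil$, so that $2d+1\le D^{1.01}$ for large $d$. Let $\be''$ be the part of $\be-\ga$ which starts at its last entry equal to $D$. By Corollary \ref{peel},
\[
Q(\be-\ga)=Q(\be'')\big(1+\negl\big),\qquad Q(T_d)=Q(T_D)\big(1+\negl\big).
\]
Let $t$ be the number of zero differences in $\be''$. If $t=0$, then $\be''=T_D$, and so $Q(\be-\ga)=Q(T_d)(1+\negl)$. If $t\ge1$, then $|\ga|\ge t(d-D)\ge td/2$. In this case $Q(\be'')\le(Cd)^{D+1+t}$, while $Q(T_D)\ge e^{-o(d)}$ by Lemma \ref{global}. Hence $Q(\be-\ga)/Q(T_d)\le e^{o(|\ga|)}$, and these terms contribute $\OO(e^{-cd})\,Q(T_d)$ to the sum in \eqref{ZU}.

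By \eqref{part}, \eqref{WG} and \eqref{identB1}, we conclude that
\[
Z_\be=G_\be\,\frac{Q(T_d)}{B_1}\big(1+\negl\big).
\]
Comparison of the two expressions for $Z_\be$ gives \eqref{QB}. \qed

\section{Counting curves of a given genus}\label{S7}

In this section we prove Theorem \ref{Th3}. By compactness we may assume that $\rho$, and hence $x$, converges as $d\to\infty$. Take a random configuration of load $T_d$, and put
\[
\mathcal N=|T_d|-\sum_jn_j .
\]
By Proposition \ref{floor}, $\mathbf P(\mathcal N=\de)=N^{d,\de}x^\de/Z_d(x)$. Recall that $\de=d^2\dot f/2$. For every real $t$, Theorem \ref{Th2} gives
\[
\E\,e^{t(\mathcal N-\de)/d}=e^{-t\de/d}\,\frac{Z_d(xe^{t/d})}{Z_d(x)}
=\exp\Big(\dot f_1t+\frac{\ddot f\,t^2}4+o(1)\Big).
\]
So $(\mathcal N-\de)/d$ converges in distribution to a Gaussian variable with mean $\dot f_1$ and variance $\ddot f/2$. To pass to a local limit theorem, we show that
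\begin{equation}\label{char}
|\E\,e^{i\theta\mathcal N}|\le e^{-c\min(d,\,d^2\theta^2)}+e^{-d},\qquad|\theta|\le\pi .
\end{equation}

Condition on all the numbers $k_{j,e}$, except those of the short letters and of the letters $(\{j\},2)$. The remaining variables at different gaps are then independent, and $\mathcal N$ is a constant plus the total number of letters $(\{j\},2)$.

Fix a gap $1<j<h$, and let $k$ be the number of letters $(\{j\},2)$. The load $T=s_j+2k$ is fixed, and so is the number $n'$ of other letters in the $j$-th word. By \eqref{add}, the conditional law $\pi$ of $k$ satisfies
\[
\frac{\pi(k+1)}{\pi(k)}=\frac{p_{(\{j\},2)}}{p_j^2}\,
\frac{(T-2k)(T-2k-1)}{(k+1)(n'+T-k)}\,.
\]
This ratio decreases with $k$. Suppose that $j\le d/2$, and that some value $k_0$ of $k$ gives $r_j+|n_j-n_j^*|\le d^{0.9}$. Then $k_0$ and $T-2k_0$ are of order $d$, and the ratio at $k_0$ is $1+o(1)$. For $|k-k_0|\le cd$, its logarithm decreases at each step by an amount between $c/d$ and $C/d$. Hence the mode of $\pi$ is $k_0+o(d)$, and $\pi(k)\ge c/\sqrt d$ within distance $\sqrt d$ of the mode. It follows that the characteristic function of $\pi$ has modulus at most $1-c\min(1,d\theta^2)$. On the event \eqref{glob} there are at least $d/4$ such gaps, which proves \eqref{char}.

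Fourier inversion and dominated convergence now give
\[
d\cdot\mathbf P(\mathcal N=\de)=\frac1{2\pi}\int_{-\pi d}^{\pi d}\E\,e^{it(\mathcal N-\de)/d}\,dt
=\frac{e^{-\dot f_1^2/\ddot f}}{\sqrt{\pi\ddot f}}+o(1).
\]
Together with \eqref{main}, this is \eqref{LLT}.

It remains to discard the reducible curves. For the profile $T_d$ the total weight of the edges drops by one at each floor. So every connected component of a floor diagram contains an edge unbounded to the left, that is, a letter covering the gap $1$. By Corollary \ref{big}, with probability $1-\negl$ all such edges end on the first $3b$ floors. By \eqref{ratio}, with probability $1-\negl$ consecutive floors among these are joined by short letters. The diagram is then connected. Since $\mathbf P(\mathcal N=\de)\ge c/d$, it is connected with probability $1-\negl$ also under the condition $\mathcal N=\de$. This conditional probability is $N_{g,d}/N^{d,\de}$, and Theorem \ref{Th3} follows. \qed

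\appendix

\section{Proof of Proposition \ref{layer}}\label{App}

Let $0<x\le X$. Suppose that a positive vector $\tilde\xi$ satisfies the bounds for $\xi$ in Proposition \ref{exist}, and that $S_j(\tilde\xi)=x(1+\ep_j)$. Average the Hessian in the proof of that proposition over the segment from $\ln\xi$ to $\ln\tilde\xi$. The averaged matrix maps $\ln\tilde\xi-\ln\xi$ to $(\ep_j)$, and it satisfies the same bounds as $M$. Therefore
\[
|\ln(\tilde\xi_j/\xi_j)|\le C\sum_ke^{-c|j-k|}|\ep_k| .
\]
For the constant vector $\tilde\xi_j=q$ we have $\ep_j=\OO(e^{-cj}+e^{-c(h-j)})$, by \eqref{xq}. For the first $h$ components of the solution with $h+1$ gaps we have $\ep_j=\OO(e^{-c(h-j)})$. It follows that $\ln(\xi_j/q)$ has a limit $y_j=\OO(e^{-cj})$ as $h\to\infty$, and that it differs from this limit by $\OO(e^{-c(h-j)})$. The symmetry $j\mapsto h+1-j$ gives the first formula in \eqref{lay}.

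For the second formula, write $\ln\det M=\sum_j(\ln M)_{jj}$, and express $\ln M$ as a Cauchy integral of the resolvent over a fixed contour around $[c,C]$. On this contour the Combes--Thomas argument gives exponential decay for the resolvents of $M$ and of its principal submatrices. Suppose that two such matrices have the same index set within distance $r$ of $j$, and that their entries there differ by at most $\ep$. Comparing each matrix with its restriction to these indices by the resolvent identity, we see that the $(j,j)$ entries of their logarithms differ by $\OO(\ep+e^{-cr})$.

We apply this for $j\le(h+1)/2$. First we compare the matrices with $h$ and $h+1$ gaps, taking $r=h/4$. Then we compare $M$ with the doubly infinite Toeplitz matrix with symbol $\hat M$, taking $r=j/2$. The logarithm of the Toeplitz matrix has the diagonal entries $\kappa$. By symmetry we obtain, for all $j$,
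\[
(\ln M)_{jj}=\kappa+v_j+v_{h+1-j}+\OO(e^{-ch}),\qquad v_j=\OO(e^{-cj}),
\]
with $v_j$ independent of $h$. Summation over $j$ gives the second formula in \eqref{lay}.

Finally we pass to complex $x$. In the unknowns $z_j=\xi_j/x$, system \eqref{eq} reads
\[
\sum_{e\ni j}w^2x^{|e|-1}z^e=1,
\]
and it is regular at $x=0$, where $z=\mathbf 1$ and $M$ is the identity. In the maximum norm, the left side is analytic and bounded on a neighborhood of the real solutions whose size does not depend on $h$. By \eqref{decay}, its derivative in $z$ has a uniformly bounded inverse. By the implicit function theorem, $\ln(\xi_j/q)$ and $\ln\det M$ are analytic in a complex neighborhood of $[0,X]$ which does not depend on $h$, and there they are $\OO(1)$ and $\OO(h)$, respectively.

By the two-constants theorem, a sequence of analytic functions which grows polynomially in this neighborhood and decays exponentially on $[0,X]$ decays exponentially in a smaller neighborhood. We apply this first to the increments in $h$ of $\ln(\xi_j/q)$ for $h\ge2j$, and to the second differences in $h$ of $\ln\det M$. It shows that $y_j$, $\kappa$ and $\kappa_0$ are analytic and uniformly bounded. We then apply it to $y_j$ and to the error terms in \eqref{lay}. \qed

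\end{document}
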